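\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{times}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title{An algorithm for the growth rate of a linear group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that computes, to any prescribed accuracy, the
exponential growth rate of a finitely generated linear group over an
arbitrary field. It applies also to monoids of invertible matrices.
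Over a number field, we show that the $n$th root of the size of the
ball of radius $n$ is within $O(\log\log n/\log n)$ of the growth rate.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a finite subset of a group, and let $B(n)$ be the set of
products of at most $n$ elements of $S$. The {\em growth rate} of $S$ is
\[
\omega=\omega(S)=\lim_{n\to\infty}|B(n)|^{1/n}=\inf_{n\geq 1}|B(n)|^{1/n}.
\]
When $S=S^{-1}$, this is the usual exponential growth rate of the group
generated by $S$. By theorems of Tits, Milnor, and Wolf, a finitely
generated linear group has growth rate $1$ precisely when it is
nilpotent-by-finite (see \cite[Chapter VII]{Harpe}). This paper is about
finding the value of $\omega$.

Counting balls gives upper bounds that converge to $\omega$; see
\cite[Section 2.3]{Loeh} for a discussion of this one-sided
computability. The difficulty is to know when to stop. For hyperbolic
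groups, and other groups with a geodesic automatic structure, the growth
series is a rational function that can be calculated \cite{EIZ}. Linear
groups need not have rational growth series \cite{Stoll}, nor finite
presentations, nor solvable membership problem. The theorems on uniform
exponential growth of linear groups \cite{BG,EMO} bound $\omega$ away
from $1$, but do not approximate it. The closest result known to us
concerns the two maps $x\mapsto\beta x$, $x\mapsto\beta x+1$ with $\beta$
algebraic: their Garsia entropy, a probabilistic analogue of
$\log\omega$, can be computed to arbitrary accuracy \cite{AKFP}. We do
not know of a published algorithm to approximate $\omega$ even for
polycyclic groups, or for subgroups of $\GL(d,\Z)$.

We solve the problem for all finitely generated linear groups. Given a
finite set $S$ of invertible matrices over a field of any characteristic,
and a rational $\varepsilon>0$, our algorithm returns an interval of
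length less than $\varepsilon$ that contains $\omega(S)$
(Theorem~\ref{main}). There is no hypothesis on the Zariski closure, and
$S$ need not be symmetric. Over number fields we also prove that
\[
\omega^n\leq |B(n)|\leq \omega^n\,2^{O(n\log\log n/\log n)}
\]
(Theorem~\ref{rate}). Two stronger statements fail. One cannot decide
whether $\omega(S)$ equals a given integer; and no algorithm that sees
only balls in the Cayley graph can approximate $\omega$, even in
$\GL(2,\Q)$.

Our method is to search for finite certificates of lower bounds. A
certificate is a list of inequalities between norms of matrices, taken at
the places of a function field and at the places of $\Q$ in a congruence
image. Its validity rests on a form of the avalanche principle of
Goldstein and Schlag \cite{GS} (see also \cite{DK}). To construct
certificates we join long words by short ones so that norms almost
multiply, an idea found in \cite{AMS,Benoist,Feng,Quint}. That technique
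requires irreducible representations. We reduce to these by working with
random geodesic words and an argument of Furstenberg--Kifer type
\cite{FK}. Over function fields there is a further obstacle: most of the
growth may come from elements of small degree, which norms do not
separate. We deal with it by inserting a suitable word between
consecutive factors.

Section~\ref{Background} introduces the representations that we use.
Section~\ref{Lower} defines certificates and states the algorithm, and
Section~\ref{Termination} proves that it terminates.
Section~\ref{NumberFields} treats the special case of number fields. We
close with two examples of what cannot be computed.

\section{Congruence homomorphisms and local representations}
\label{Background}

Logarithms are to base $2$, and $u^g=g^{-1}ug$. Throughout,
$S\subseteq\GL(d,\F)$ is finite, and $\Gamma$ and $G$ are the monoid and
the group generated by $S$.

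\subsection{The field}

Let $k$ be the prime subfield of $\F$. We may replace $\F$ by the field
generated by the entries of $S$. This is a finite extension of a rational
function field $K=k(x_1,\ldots,x_r)$, $r\geq 0$, and we assume that it is
given by a $K$-basis and its multiplication table. Restriction of scalars
embeds $\GL(d,\F)$ in $\GL(d\,|\F:K|,K)$. So from now on $\F=K$.

Choose a non-zero polynomial $f$ such that $G\leq\GL(d,R)$, where
$R=k[x_1,\ldots,x_r,1/f]$. A point over the algebraic closure of $k$ at
which $f$ does not vanish determines a maximal ideal $\mm$ of $R$. For
$t\geq 1$ the algebra $R/\mm^t$ has finite dimension over $k$. Thus
reduction modulo $\mm^t$ gives a {\em congruence homomorphism}
\[
\psi_t:G\rightarrow\GL(d,R/\mm^t)\leq\GL(d\dim_k(R/\mm^t),k).
\]
Since $\bigcap_t\mm^t=0$, reduction is injective on any given
finite-dimensional $k$-subspace of $\Mat(d,R)$ once $t$ is large enough.

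\subsection{Local representations}

A {\em local representation of level $t$} is one of the following
finitely many representations of $G$ over a valued field.
\begin{itemize}
\item[I.] ({\em Geometric}; present if $r>0$.) The inclusion of $G$ in
$\GL(d,K)$, with absolute value $|z|=2^{\deg z}$, or
$|z|=2^{-\mathrm{ord}_q z}$ for an irreducible factor $q$ of $f$.
\item[II.] ({\em Arithmetic}; present if $k=\Q$.) The representation
$\psi_t$ over $\R$, or over $\Q_p$ for a prime $p$ that divides a
denominator in $\psi_t(S\cup S^{-1})$.
\end{itemize}
Column spaces and their exterior powers carry the Euclidean norm over
$\R$, and the maximum norm otherwise. Matrices carry the operator norm.
The next lemma follows by clearing denominators.

\begin{lemma}\label{heights}
Fix $t$, and let $D\geq 1$ be an integer.
\begin{itemize}
\item[{\rm (i)}] If $u\in\Mat(d,R)$ and $\log\|u\|\leq D$ for every
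geometric absolute value, then the entries of $f^Du$ are polynomials of
degree $O(D)$.
\item[{\rm (ii)}] The elements $g\in G$ such that $\log\|\rho(g)\|\leq D$
for every arithmetic $\rho$ have at most $2^{O(D)}$ images under $\psi_t$.
\end{itemize}
\end{lemma}

In positive characteristic, (ii) just says that $\psi_t(G)$ is finite.

\subsection{Random geodesic words}

Order $S$, and call a word over $S$ {\em normal} if it is the least word,
first by length and then lexicographically, that represents its value in
$\Gamma$. Subwords of normal words are normal. Let $\mathcal W_n$ be the
set of normal words of length $n$, identified with a subset of $\Gamma$.
Suppose that $\Gamma$ is infinite. Then $|\mathcal W_n|$ is
submultiplicative and $|\mathcal W_n|^{1/n}\to\omega$, so
$|\mathcal W_n|\geq\omega^n$. We write $H$ for Shannon entropy.

\begin{lemma}\label{process}
There is a stationary sequence of random elements of $S$ such that the
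word $X_n$ formed by its first $n$ terms is almost surely normal, and
$H(X_n)\geq n\log\omega$, for all $n$.
\end{lemma}
\begin{proof}
This is the usual construction of a measure of maximal entropy. Let
$X_{n,M}$ be the subword of length $n$, at a uniformly random position,
of a uniformly random element of $\mathcal W_M$. The subwords whose
positions lie in one residue class modulo $n$ cover all but at most $2n$
letters. By subadditivity and concavity of entropy,
\[
M\log\omega\leq\log|\mathcal W_M|\leq (M/n)H(X_{n,M})+2n\log|S|.
\]
Let $M\to\infty$ along a subsequence on which the law of $X_{n,M}$
converges for every $n$. The limit laws are consistent and shift
invariant.
\end{proof}

Let $\mathcal B$ be the set of $u\in\Mat(d,K)$ whose $G$-conjugates span
a finite-dimensional space over $k$. This is a $G$-invariant
$K$-subalgebra of $\Mat(d,K)$. Hence
\[
N=G\cap\mathcal B
\]
is a normal subgroup of $G$. We will use the geometric representations to
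distinguish cosets of $N$. The following proposition shows that one
congruence image accounts for nearly all the remaining entropy.

\begin{proposition}\label{entropy}
For each $\varepsilon>0$ there exists $t$ such that the homomorphism
$Y:g\mapsto(gN,\psi_t(g))$ satisfies
$H(Y(X_n))\geq n(\log\omega-\varepsilon)$ for infinitely many $n$.
\end{proposition}
\begin{proof}
Let $Z$ be the centre of $N$, and $Z_u$ its subgroup of unipotent
elements. Both are normal in $G$. Let $\pi:G\to G/Z_u$ be the projection.

We first show that $Z\cap B(n)^{-1}B(n)$ has $n^{O(1)}$ images under
$\pi$. The group $G$ permutes the joint generalized eigenspaces $V_\chi$
of $Z$ in $\overline K^d$. So a subgroup $G_1\geq Z$ of finite index
preserves each of them. The determinants on the $V_\chi$ define a
homomorphism from $G_1$ onto a finitely generated abelian group, which
takes $n^{O(1)}$ values on $G_1\cap B(n)^{-1}B(n)$. For $z\in Z$, these
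determinants leave at most $d$ choices for each eigenvalue $\chi(z)$, and
the $\chi(z)$ determine $\pi(z)$. The claim follows.

The sequence $H(\pi(X_n))$ is subadditive. Choose $l$ such that
$H(\pi(X_l))/l$ is within $\varepsilon/2$ of $\inf_n H(\pi(X_n))/n$. Let
$W_1$ be the $k$-enveloping algebra of the normal closure in $G$ of the
finite set $Z_u\cap B(l)^{-1}B(l)$. Since $Z_u\subseteq\mathcal B$, this
algebra is generated by finitely many commuting unipotent matrices, and
so has finite dimension over $k$. Let $W_2$ be the $k$-span of the
$G$-conjugates of a maximal $K$-linearly independent subset of $N$. It
too has finite dimension. Choose $t$ such that reduction modulo $\mm^t$
is injective on $W_1+W_2$.

If $u\in N$ and $\psi_t(u)=1$, then $w^u-w$ lies in $W_2$ and reduces to
zero for all $w\in W_2$. Thus $u\in Z$. By the claim above,
\[
H(\pi(X_n)\mid Y(X_n))=O(\log n).
\]
Now let $l$ divide $n$. Cut $X_n$ into blocks of length $l$, and let
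$\Pi_n$ be the sequence of their images under $\pi$. Since $\Pi_n$
determines $\pi(X_n)$,
\[
H(\Pi_n\mid\pi(X_n))\leq (n/l)H(\pi(X_l))-H(\pi(X_n))\leq\varepsilon n/2.
\]
If $g,g'\in\mathcal W_n$ give the same sequence $\Pi_n$, then $g^{-1}g'$
is a product of conjugates of elements of $Z_u\cap B(l)^{-1}B(l)$, and so
lies in $W_1$. If also $\psi_t(g)=\psi_t(g')$, then $g=g'$. Therefore
$\Pi_n$ and $Y(X_n)$ together determine $X_n$, and
\[
n\log\omega\leq H(X_n)\leq H(Y(X_n))+\varepsilon n/2+O(\log n).\qedhere
\]
\end{proof}

\begin{remark}
Pairing a congruence homomorphism with the enveloping algebra of a normal
closure is a technique from \cite[Sections 2--3]{DFO}. Here the algebra
is taken over the prime field, and the congruence image may be infinite.
\end{remark}

\section{Computing the growth rate}
\label{Lower}

\subsection{Preliminaries}

In this subsection, matrices are invertible of degree $e$ over $\R$ or a
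non-archimedean valued field. Each such $g$ is a diagonal matrix
multiplied on both sides by isometries. The absolute values
$s_1\geq\cdots\geq s_e$ of the diagonal entries satisfy
\[
\sigma_j(g):=\log\|\Lambda^jg\|=\log(s_1\cdots s_j),\qquad 0\leq j\leq e.
\]
Let $F$ be a full flag, and let $\xi_j$ be the exterior product of a
basis of its $j$-dimensional term. Put
\[
\delta_j(g,F)=\sigma_j(g)-\log\frac{\|g\xi_j\|}{\|\xi_j\|}\geq 0,
\qquad \delta(g,F)=\max_j\delta_j(g,F).
\]
For every $g$ there is a flag $F$ with $\delta(g,F)=0$. The isometry
group is transitive on full flags. So after multiplying $g$ by isometries
we may assume that $F$ and $gF$ are the standard flag. Then $g$ is upper
triangular, and $\delta_j(g,F)=\sigma_j(g)-\log|g_{11}\cdots g_{jj}|$.

\begin{lemma}\label{prefix}
Let $\eta\geq e$. Suppose that $gF=g'F'$, that $\delta(g,F)$ and
$\delta(g',F')$ are at most $\eta$, and that
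$|\sigma_j(g)-\sigma_j(g')|\leq\eta$ for all $j$. Then
$\log\|g^{-1}g'\|\leq 8e\eta$.
\end{lemma}
\begin{proof}
Multiply $g$, $g'$ on the left by a common isometry, and on the right by
two isometries, so that $F$, $F'$, and $gF$ are standard. For $l>j$, the
product $g_{11}\cdots g_{j-1,j-1}g_{jl}$ is a minor of order $j$, so has
absolute value at most $2^{\sigma_j(g)}$. Hence
$|g_{jl}|\leq 2^\eta|g_{jj}|$. That is, $g=DU$ where $D$ is diagonal and
$U$ is unitriangular with entries of absolute value at most $2^\eta$.
Likewise $g'=D'U'$. We have $\|U'\|\leq e2^\eta$ and
$\|U^{-1}\|\leq e2^{(e-1)(\eta+1)}$. The numbers
$\log|g_{11}\cdots g_{jj}|$ and $\log|g'_{11}\cdots g'_{jj}|$ differ by
at most $2\eta$, so $\|D^{-1}D'\|\leq 2^{4\eta}$. Thus
$\log\|g^{-1}g'\|\leq(e+7)\eta$.
\end{proof}

The next lemma is an avalanche principle (cf.\ \cite{DK,GS}) in which no
gap between singular values is assumed.

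\begin{lemma}\label{avalanche}
Let $\eta\geq e$. Suppose that $g_1,\ldots,g_m$ satisfy
\[
|\sigma_j(g_i)-\sigma_j(g_1)|\leq\eta,\qquad
\sigma_j(g_ig_{i+1})\geq\sigma_j(g_i)+\sigma_j(g_{i+1})-\eta
\]
for all $i$, $j$. If $\delta(g_m,F)=0$ then
$\delta(g_1,g_2\cdots g_mF)\leq 14e^2\eta$.
\end{lemma}
\begin{proof}
Put $F^{(i)}=g_{i+1}\cdots g_mF$ and $\delta_j=\delta_j(g_1,F^{(1)})$.
Call $j$ a {\em break} if $j\in\{0,e\}$ or $\log(s_j/s_{j+1})\geq 10\eta$
for the singular values of $g_1$.

We show that $\delta_j\leq 2\eta$ at each break. This is clear for
$j=0,e$. Otherwise, since
$\log(s_j/s_{j+1})=2\sigma_j-\sigma_{j-1}-\sigma_{j+1}$, the
corresponding quantity for every $g_i$ is at least $6\eta\geq 2\eta+4$.
Set $\beta=2^{-\eta-1}$ and $\gamma=\beta^2/4$. Let $A$ and $A'$ be
scalar multiples of $\Lambda^jg_i$ and $\Lambda^jg_{i+1}$ of norm $1$.
Then $\|AA'\|\geq 2\beta$, and $\|A'-P\|\leq\gamma$ for some $P$ of rank
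$1$ and norm $1$. Let $\xi$ be a unit vector with $\|A'\xi\|\geq\beta$.
As $\|AP\xi\|=\|AP\|\,\|P\xi\|$,
\[
\|AA'\xi\|\geq(2\beta-\gamma)(\|A'\xi\|-\gamma)-\gamma
\geq 2\beta\|A'\xi\|-3\gamma\geq\beta\|A'\xi\|.
\]
So $\delta_j(g_{i+1},F^{(i+1)})\leq\eta+1$ implies that
$\delta_j(g_i,F^{(i)})\leq\eta+1$. Descending induction from $i=m$ gives
$\delta_j\leq\eta+1\leq 2\eta$.

Now let $a<j<b$, where $a$ and $b$ are consecutive breaks. Make $g_1$
upper triangular with respect to $F^{(1)}$ and $g_1F^{(1)}$, with
diagonal entries $p_1,\ldots,p_e$. Let $a<l\leq b$. Since
$p_1\cdots p_ap_l$ is a minor of order $a+1$,
\[
\log|p_l|\leq\log s_{a+1}+2\eta\leq\log s_l+10e\eta+2\eta.
\]
Hence
$\delta_j=\delta_b+\sum_{j<l\leq b}(\log|p_l|-\log s_l)\leq 14e^2\eta$.
\end{proof}

\subsection{Certificates}

Fix a level $t$, and write $e_\rho$ for the degree of a local
representation $\rho$. Let $\mathcal S$ be the finite family of functions
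$g\mapsto\sigma_j(\rho(g))$ on $G$, where $\rho$ is local and
$1\leq j\leq e_\rho$. Say that $g,g'\in G$ are {\em $\eta$-close} if
\[
\log\|\rho(g^{-1}g')^{\pm 1}\|\leq 112\,e_\rho^3\,\eta
\]
for both signs and every local $\rho$.

A {\em certificate} consists of positive integers $t$, $n$, $Q$, and
$\eta\geq\max_\rho e_\rho$, and a non-empty set $T\subseteq B(n)$, such
that the following hold.
\begin{itemize}
\item[(C1)] $|\sigma(g)-\sigma(g')|\leq\eta$ for all $g,g'\in T$ and
$\sigma\in\mathcal S$.
\item[(C2)] For each $g\in T$ there is a set $T_g$ of $Q$ elements of
$T$, no two of them $\eta$-close, such that
$\sigma(gg')\geq\sigma(g)+\sigma(g')-\eta$ for all $g'\in T_g$ and
$\sigma\in\mathcal S$.
\end{itemize}
The {\em value} of the certificate is $Q^{1/n}$. After exponentiation,
all these conditions are comparisons of real algebraic numbers, so they
can be tested exactly.

\begin{proposition}\label{sound}
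The value of a certificate is at most $\omega$.
\end{proposition}
\begin{proof}
Fix $g_1\in T$. There are $Q^{m-1}$ sequences $g_1,\ldots,g_m$ with
$g_{i+1}\in T_{g_i}$ for all $i$. At least $Q^{m-1}/|T|$ of them have the
same last term. Suppose that two of these, $(g_i)$ and $(g_i')$, have the
same product, and first differ at position $i$. Then
$g_i\cdots g_m=g_i'\cdots g_m'$. In each local representation, choose $F$
with $\delta(g_m,F)=0$. By Lemma~\ref{avalanche}, we may apply
Lemma~\ref{prefix} to $g_i$, $g_i'$ and the flags $g_{i+1}\cdots g_mF$,
$g_{i+1}'\cdots g_m'F$, with $14e_\rho^2\eta$ in place of $\eta$. So
$g_i$ and $g_i'$ are $\eta$-close. This is impossible, because they are
distinct elements of $T_{g_{i-1}}$. Thus $|B(mn)|\geq Q^{m-1}/|T|$ for
all $m$.
\end{proof}

This leads to the following procedure.

\bigskip

${\tt GrowthRate}(S,\varepsilon)$

\medskip

Input: a finite subset $S$ of $\GL(d,R)$, and a rational number
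$\varepsilon>0$.

Output: real algebraic numbers $L$, $U$ such that
$L\leq\omega(S)\leq U<L+\varepsilon$.

\medskip

\begin{enumerate}
\item $M:=1$.
\item $U:=|B(M)|^{1/M}$.
\item List the certificates with $t,n,\eta\leq M$. Let $L$ be the
maximum of $1$ and their values.
\item If $U-L<\varepsilon$ then return $L$, $U$. Otherwise set $M:=M+1$
and go to (2).
\end{enumerate}

\medskip

Step (3) is a finite search. The output is correct by
Proposition~\ref{sound}.

\section{Termination}
\label{Termination}

If $\Gamma$ is finite then $\omega=1$ and ${\tt GrowthRate}$ halts. We
assume from now on that $\Gamma$ is infinite, and construct certificates
with values near $\omega$.

\subsection{Preliminaries}

Fix $t$. Implied constants may depend on $S$ and $t$. Give $G$ the
Zariski topology from the embedding $g\mapsto\mathrm{diag}(g,\psi_t(g))$
over $K$. Its identity component $G^\circ$ is an irreducible normal
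subgroup of finite index. A closed submonoid of a linear group is a
subgroup, so $\Gamma^\circ=\Gamma\cap G^\circ$ is dense in $G^\circ$.
Also $\Gamma$ meets every coset of $G^\circ$, and $\Gamma^\circ$
generates $G^\circ$ as a group. Indeed, a Schreier generator $asb^{-1}$
with $a,b\in\Gamma$ and $s\in S$ equals $(asc)(bc)^{-1}$, where
$c\in\Gamma\cap b^{-1}G^\circ$.

Extend each absolute value to an algebraic closure. For
$\sigma=\sigma_j\circ\rho\in\mathcal S$, let $I(\sigma)$ index the
composition factors of $\Lambda^j\rho$ as a $G^\circ$-module over that
closure. Let $I_0$ index the pairs consisting of a geometric absolute
value and a composition factor of the $G^\circ$-module
$\Mat(d,\overline K)$ under conjugation (written on row vectors). Let $I$
be the disjoint union of $I_0$ and the $I(\sigma)$. Each $i\in I$ gives
an absolutely irreducible matrix representation $L_i$ of $G^\circ$ over a
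valued field. Put
\[
\ell_i(g)=\log\|L_i(g)\|,\qquad \mu_i(g)=\lim_{m\to\infty}\ell_i(g^m)/m.
\]
Thus $\mu_i(g)$ is the logarithm of the spectral radius of $L_i(g)$. We
regard $\ell(g)$ and $\mu(g)$ as vectors in $\R^I$.

\begin{lemma}\label{glue}
There is a finite set $\Sigma\subseteq\Gamma^\circ$ with the following
properties, where the error terms are uniform in $g,g'\in G^\circ$.
\begin{itemize}
\item[{\rm (i)}] Given a non-zero matrix coefficient $\varphi$ of the
conjugation action of $G^\circ$, there exists $c\in\Sigma$ such that
$\varphi(c)\neq 0$ and $\ell(gcg')=\ell(g)+\ell(g')+O(1)$.
\item[{\rm (ii)}] There exists $c\in\Sigma$ such that
$\mu(gc)=\ell(g)+O(1)$.
\end{itemize}
\end{lemma}
\begin{proof}
(Cf.\ \cite{AMS,Feng}.) The matrix coefficients of the $L_i$ and of the
conjugation action span a space of functions $G^\circ\to\overline K$, of
dimension $v$ say. Since $\Gamma^\circ$ is dense in the irreducible space
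$G^\circ$, we can choose $(|I|+1)v$ elements of $\Gamma^\circ$, one at a
time, so that evaluations at any $v$ of them are linearly independent.
These form $\Sigma$. The function $\varphi$ vanishes at fewer than $v$ of
them.

Let $\Sigma'\subseteq\Sigma$ have size $v$. By Burnside's theorem, each
matrix unit is a linear combination of $L_i(\Sigma')$. Fix such
expressions; they involve only finitely many coefficients. For any
matrices $A$, $A'$ there is a matrix unit $P$ such that $\|APA'\|$ is at
least a constant times $\|A\|\,\|A'\|$. So, for a suitable constant $C$,
some $c\in\Sigma'$ satisfies $\ell_i(gcg')\geq\ell_i(g)+\ell_i(g')-C$.
This inequality therefore fails for fewer than $v$ elements of $\Sigma$.
Hence one $c$ serves for all $i$ and for $\varphi$. The reverse
inequality holds by submultiplicativity. This proves (i).

In the same way, some $c$ satisfies
$\log|\mathrm{tr}\,L_i(gc)|\geq\ell_i(g)-C$ for all $i$, which gives (ii).
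\end{proof}

For $\sigma=\sigma_j\circ\rho$ and $g\in G$, let $\tau_\sigma(g)$ be the
largest logarithmic norm of $g$ on a composition factor of
$\Lambda^j\rho$ as a $G$-module over the algebraic closure. Then
$\tau_\sigma$ is subadditive and $\tau_\sigma\leq\sigma+O(1)$. By
Clifford's theorem, these factors are completely reducible under
$G^\circ$. Therefore
\begin{equation}\label{clifford}
\tau_\sigma(g)=\max_{i\in I(\sigma)}\ell_i(g)+O(1)\qquad(g\in G^\circ).
\end{equation}
Define
\[
\Delta(g)=\sum_{\sigma\in\mathcal S}|\sigma(g)-\tau_\sigma(g)|
=\sum_{\sigma\in\mathcal S}\big(\sigma(g)-\tau_\sigma(g)\big)+O(1).
\]

\begin{lemma}\label{blocks}
If $w_1,\ldots,w_q\in B(l)$ then
$\sigma(w_1\cdots w_q)\leq\sum_\nu\tau_\sigma(w_\nu)+O(q+l)$.
\end{lemma}
\begin{proof}
(Cf.\ \cite{FK}.) Write $\Lambda^j\rho$ in block triangular form along a
composition series. The entries of the matrix of $w_\nu$ have absolute
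value at most $2^{O(l)}$, while
$\tau_\sigma(w_\nu)\geq-\tau_\sigma(w_\nu^{-1})\geq-O(l)$. Conjugate by a
block scalar matrix $\mathrm{diag}(1,z,z^2,\ldots)$, with
$\big|\log|z|\big|=O(l)$, so that for every $\nu$ all entries outside the
diagonal blocks have absolute value at most $2^{\tau_\sigma(w_\nu)}$.
Each factor then has logarithmic norm at most $\tau_\sigma(w_\nu)+O(1)$.
Undoing the conjugation costs $O(l)$.
\end{proof}

\begin{lemma}\label{build}
Let $D\geq 1$, and let $A\subseteq\Gamma^\circ\cap B(n)$ be non-empty.
Suppose that for each $\sigma\in\mathcal S$ there are $i\in I(\sigma)$
and $\kappa_\sigma\in\R$ such that $\sigma(b)$ and $\ell_i(b)$ are within
$D$ of $\kappa_\sigma$ for all $b\in A$. Then there is an integer
$\eta=O(D)$ with the following property. If each element of $A$ is
$\eta$-close to at most $P$ elements of $A$, then there is a certificate
with $T\subseteq B(n+O(1))$ and $Q\geq|A|/(P|\Sigma|)$.
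\end{lemma}
\begin{proof}
On $\Sigma A$, both $\sigma$ and $\ell_i$ equal $\kappa_\sigma+O(D)$. For
$g\in\Sigma A$ and $b\in A$, Lemma~\ref{glue}~(i) gives
$c=c(g,b)\in\Sigma$ such that, for all $\sigma$,
\[
\sigma(gcb)\geq\ell_i(gcb)-O(1)\geq\sigma(g)+\sigma(cb)-O(D).
\]
Choose $\eta=O(D)$ larger than all the $e_\rho$ and twice these error
terms. Let $A'$ be a maximal subset of $A$ in which no two elements are
$\eta$-close, so that $|A'|\geq|A|/P$. Put $T=\Sigma A'$. Given $g\in T$,
let $c$ be the most frequent value of $c(g,b)$ on $A'$, and take $T_g$
from the corresponding elements $cb$. Left multiplication by $c$ does not
affect closeness, so (C1) and (C2) hold.
\end{proof}

\subsection{Separating cosets of $N$}

\begin{lemma}\label{direction}
Let $\lambda\in\R^I$ be the limit of $\ell(a_n)/n$, where
$a_n\in\Gamma^\circ$ and $n\to\infty$ along a subsequence. Then there
exists $y\in\Gamma^\circ$ such that
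\begin{itemize}
\item[{\rm (a)}] $\lambda_i>\lambda_{i'}$ implies that
$\mu_i(y)>\mu_{i'}(y)$;
\item[{\rm (b)}] if $i\in I_0$ and $\mu_i(y)=0$, then $L_i(\Gamma^\circ)$
is bounded.
\end{itemize}
\end{lemma}
\begin{proof}
(Cf.\ the limit cone in \cite{Benoist}.) Let $I_1$ be the set of
$i\in I_0$ such that $L_i(\Gamma^\circ)$ is unbounded. By
Lemma~\ref{glue}~(ii), for each $i\in I_1$ there is $y_i\in\Gamma^\circ$
with $\mu_i(y_i)>0$. For suitable small $\theta_i>0$, the vector
$\lambda'=\lambda+\sum_{i\in I_1}\theta_i\mu(y_i)$ has non-zero
coordinates on $I_1$, and retains every strict inequality between
coordinates of $\lambda$. Join $a_n$ and the
$y_i^{\lfloor\theta_in\rfloor}$ by Lemma~\ref{glue}~(i), and then apply
Lemma~\ref{glue}~(ii). We obtain $g_n\in\Gamma^\circ$ with
$\mu(g_n)/n\to\lambda'$. Take $y=g_n$ for a large $n$.
\end{proof}

Fix such an element $y$. Decompose $\Mat(d,K)$ into primary components
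under conjugation by $y$. Let $E$ be the sum of the components whose
monic irreducible polynomials have coefficients in $k$, and let $E_*$ be
the largest $KG^\circ$-submodule of $E$.

\begin{lemma}\label{neutral}
Let $u\in\Mat(d,R)$.
\begin{itemize}
\item[{\rm (i)}] There is a constant $C$, independent of $u$, with the
following property. If $D\geq 1$, $m>CD$, and both $u$ and $u^{y^m}$ have
logarithmic norm at most $D$ for every geometric absolute value, then
$u\in E$.
\item[{\rm (ii)}] If $u\in E_*$ then $u\in\mathcal B$.
\end{itemize}
\end{lemma}
\begin{proof}
Both parts are trivial if $r=0$, so let $r>0$.

(i) For each primary component outside $E$, fix a root $\alpha$ of its
polynomial, and a Jordan basis over $K(\alpha)$ of the generalized
$\alpha$-eigenspace. Some coefficient of the polynomial is non-constant,
so has negative value under $-\deg$ or under $\mathrm{ord}_q$ for an
irreducible polynomial $q$. Hence we can fix an extension $w$ of that
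valuation to $K(\alpha)$ with $w(\alpha)<0$.

Suppose that $u\notin E$. Then $u$ has non-zero projection to one of the
chosen Jordan blocks. Its leading non-zero coordinate $\varphi$ in that
block satisfies $\varphi(u^{y^m})=\alpha^m\varphi(u)\neq 0$. There are
only finitely many possibilities for $\varphi$. By
Lemma~\ref{heights}~(i), the coordinates of $\varphi(u)$ in a fixed
$K$-basis of $K(\alpha)$ have numerators and denominators of degree
$O(D)$. By Cramer's rule, so do those of $\varphi(u)^{-1}$. Thus
$|w(\varphi(u))|=O(D)$, and likewise $|w(\varphi(u^{y^m}))|=O(D)$. It
follows that $m=O(D)$.

(ii) The eigenvalues of $y$ on $E_*$ are algebraic over $k$, so have
absolute value $1$. By Lemma~\ref{direction}~(b), $\Gamma^\circ$ is
bounded on each composition factor $L_i$ of $E_*\otimes\overline K$, for
every geometric absolute value. Let $g\in\Gamma^\circ$. Then
$|\det L_i(g)|\leq 1$ for all these $i$. The determinant of $g$ on $E_*$
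lies in $K$ and is integral over $R$, so lies in $R$. Its geometric
absolute values are all at most $1$, so it is a constant. Hence
$|\det L_i(g)|=1$.

The span of $L_i(\Gamma^\circ)$ over the valuation ring is a bounded
ring. By the Cayley--Hamilton theorem it contains every $L_i(g)^{-1}$,
and therefore contains $L_i(G^\circ)$. Now write a finite symmetric
generating set of $G^\circ$ in block triangular form on
$E_*\otimes\overline K$. Each block of a product of generators is a sum
of terms, each of which has fewer than $d^2$ factors from off-diagonal
blocks of generators, separated by elements of the bounded groups
$L_i(G^\circ)$. By the ultrametric inequality, $G^\circ$ is bounded on
$E_*$. So the $G^\circ$-conjugates of $u$ span a finite-dimensional
$k$-space, by Lemma~\ref{heights}~(i). Since $|G:G^\circ|$ is finite,
$u\in\mathcal B$.
\end{proof}

\subsection{Construction of certificates}

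\begin{theorem}\label{main}
${\tt GrowthRate}(S,\varepsilon)$ terminates on every input. Thus the
growth rate of a finite set of invertible matrices over a finitely
generated field can be computed to any prescribed accuracy.
\end{theorem}
\begin{proof}
We may assume that $\omega>1$. Let $0<\varepsilon<\log\omega$. It
suffices to find certificates whose values have logarithm at least
$(\log\omega-\varepsilon)/(1+\varepsilon)-o(1)$. Take $t$ and $Y$ from
Proposition~\ref{entropy}. Below, $n\to\infty$ through integers allowed
by that proposition, and all estimates are uniform over the sets that we
construct.

\medskip

{\em Step 1: a large set of words with the same norms.} By stationarity,
$\Ex\,\tau_\sigma(X_n)$ is subadditive, so $\Ex\,\tau_\sigma(X_n)/n$
converges. Lemma~\ref{blocks} gives
\[
\Ex\,\sigma(X_n)\leq(n/l)\,\Ex\,\tau_\sigma(X_l)+O(n/l+l).
\]
Letting $n\to\infty$ and then $l\to\infty$, we see that
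$\Ex\,\Delta(X_n)=o(n)$. So $\Delta(X_n)=o(n)$ on an event of probability
$1-o(1)$. Since $X_n$ takes at most $|S|^n$ values, $Y(X_n)$ takes at
least $2^{H(Y(X_n))-o(n)}$ values on this event. Choose one word for each
value.

Keep those words that lie in the most frequent coset of $G^\circ$.
Multiply them on the right by a common element of $\Gamma$ of bounded
length, so that they lie in $\Gamma^\circ$. The integer parts of the
$\ell_i$ take $n^{O(1)}$ joint values; keep only the most frequent one.
After passing to a subsequence, we have sets
$A_n\subseteq\Gamma^\circ\cap B(n+O(1))$ and a vector $\lambda\in\R^I$
such that $Y$ is injective on $A_n$,
\begin{equation}\label{size}
\log|A_n|\geq n(\log\omega-\varepsilon)-o(n),
\end{equation}
and, by \eqref{clifford},
\begin{equation}\label{norms}
\ell(a)=n\lambda+o(n),\qquad
\sigma(a)=n\max_{i\in I(\sigma)}\lambda_i+o(n)\qquad(a\in A_n).
\end{equation}

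\medskip

{\em Step 2: the inserted word.} Take $y$ from Lemma~\ref{direction}, and
put $J=d^2$. Let $m=\lfloor\theta n\rfloor$, where the constant
$\theta>0$ is so small that $J+1$ copies of $y^m$ have total length at
most $\varepsilon n$. Starting from $p_0=1$ and $V_0=E$, define
\[
p_{\nu+1}=p_\nu y^mc_\nu,\qquad V_{\nu+1}=E\cap V_\nu^{\,y^mc_\nu}
\qquad(0\leq\nu<J).
\]
Here $c_\nu\in\Sigma$ is obtained by applying Lemma~\ref{glue}~(i) to
$p_\nu y^m$ and $y^m$, with the following choice of $\varphi$. If
$V_\nu\subseteq E_*$, take $\varphi=1$; then $V_{\nu+1}\subseteq E_*$.
Otherwise, some $v\in V_\nu^{\,y^m}$ has a $G^\circ$-conjugate outside
$E$. Take $\varphi(g)=\chi(v^g)$, where the linear functional $\chi$
vanishes on $E$ but not on that conjugate. Then
$\dim V_{\nu+1}<\dim V_\nu$. It follows that $V_J\subseteq E_*$, and hence
\begin{equation}\label{trap}
u^{p_\nu}\in E\ \text{ for }0\leq\nu\leq J
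\quad\Longrightarrow\quad u\in E_*.
\end{equation}

Put $h=p_Jy^m$, so that $\ell(h)=(J+1)m\mu(y)+o(n)$. By
Lemma~\ref{glue}~(i), there is one $c\in\Sigma$ such that
$\ell(ach)=\ell(a)+\ell(h)+O(1)$ for at least $|A_n|/|\Sigma|$ elements
$a\in A_n$. Replace $A_n$ by the set of these products $ac$. The
conclusions of Step 1 still hold.

For $\sigma\in\mathcal S$, choose $i\in I(\sigma)$ with $\mu_i(y)$
maximal. Then $\sigma(y^m)=m\mu_i(y)+o(n)$ by the spectral radius
formula. By Lemma~\ref{direction}~(a), $\lambda_i$ is maximal on
$I(\sigma)$ too, so $\sigma(a)=n\lambda_i+o(n)$ by \eqref{norms}. Put
$\kappa_\sigma=n\lambda_i+(J+1)m\mu_i(y)$. For $b=ah\in A_nh$,
\begin{equation}\label{straight}
\begin{split}
\kappa_\sigma-o(n)\leq\ell_i(b)&\leq\sigma(b)+O(1)\\
&\leq\sigma(a)+(J+1)\sigma(y^m)+O(1)\leq\kappa_\sigma+o(n).
\end{split}
\end{equation}
So Lemma~\ref{build} applies to $A_nh$, with $\eta=o(n)$.

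\medskip

{\em Step 3: few elements are close.} Suppose that $b=ah$ and $b'=a'h$
are $\eta$-close, where $a,a'\in A_n$. Put $u=a^{-1}a'$. Let $p$ be one
of the prefixes $p_\nu$, $p_\nu y^m$ of $h$, and write $h=pz$. Bound
$\sigma(ap)$ and $\sigma(z)$ above by subadditivity, as in
\eqref{straight}. The two bounds have sum $\sigma(b)+o(n)$, so each is
attained up to $o(n)$. The same applies to $a'$. Thus
\[
\sigma(ap)+\sigma(z)=\sigma(b)+o(n),\qquad\sigma(a'p)=\sigma(ap)+o(n).
\]

Work in a geometric representation. Choose $F$ with $\delta(b,F)=0$, and
put $F'=b'^{-1}bF$. Since $\log\|b'^{-1}b\|\leq o(n)$ and
$\sigma_j(b')=\sigma_j(b)+o(n)$, we have $\delta(b',F')=o(n)$. Now
\[
\delta_j(ap,zF)\leq\delta_j(b,F)+\sigma_j(ap)+\sigma_j(z)-\sigma_j(b)=o(n),
\]
and similarly $\delta_j(a'p,zF')=o(n)$. As $ap(zF)=a'p(zF')$,
Lemma~\ref{prefix} shows that $u^p=(ap)^{-1}(a'p)$ has logarithmic norm
at most $o(n)$.

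This holds for every geometric absolute value and every choice of $p$,
whereas $m$ grows linearly in $n$. So, for large $n$,
Lemma~\ref{neutral}~(i) gives $u^{p_\nu}\in E$ for all $\nu$. By
\eqref{trap} and Lemma~\ref{neutral}~(ii), $u\in N$. Hence $b'N=bN$. By
Lemma~\ref{heights}~(ii), once $b$ is given there are at most $2^{o(n)}$
possibilities for $\psi_t(b')$, and therefore for $Y(b')$. Since $Y$ is
injective on $A_nh$, we may take $P=2^{o(n)}$ in Lemma~\ref{build}.

By \eqref{size}, the resulting certificate has
$\log Q\geq n(\log\omega-\varepsilon)-o(n)$, and the elements of its set
$T$ have length at most $(1+\varepsilon)n+O(1)$. This completes the proof.
\end{proof}

Polycyclic-by-finite groups are linear over $\Z$, so the following
includes them.

\begin{corollary}
The growth rate of a finitely generated linear group, with respect to any
finite generating set, is a computable real number.
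\end{corollary}

\section{Groups over number fields}
\label{NumberFields}

Over a number field we have $K=R=\Q$. There are no geometric
representations, and $\psi_1$ is the identity map. No inserted word is
needed, and the argument becomes quantitative.

\begin{lemma}\label{count}
Let $K=\Q$, $n\geq 2$, and $D\geq 0$. The number of $g\in B(n)$ with
$\Delta(g)\leq D$ is at most $\omega^n2^{O(D+\log n)}$.
\end{lemma}
\begin{proof}
As in Step 1 above, at the cost of a factor $n^{O(1)}$ we may replace
these elements by a set $A\subseteq\Gamma^\circ\cap B(n+O(1))$ on which
$\Delta\leq D+O(1)$ and each $\ell_i$ varies by at most $1$. By
\eqref{clifford}, Lemma~\ref{build} applies with $\eta=O(D+1)$. By
Lemma~\ref{heights}~(ii) we may take $P=2^{O(D+1)}$.
Proposition~\ref{sound} now gives $|A|\leq P|\Sigma|\,\omega^{n+O(1)}$.
\end{proof}

\begin{theorem}\label{rate}
Let $S$ be a finite set of invertible matrices over a number field. There
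is a constant $C$ such that
\[
\omega^M\leq|B(M)|\leq\omega^M\,2^{\,CM\log\log M/\log M}
\qquad\text{for all }M\geq 4.
\]
\end{theorem}
\begin{proof}
We may assume that $\Gamma$ is infinite, and it is enough to prove the
upper bound for $|\mathcal W_M|$ when $M$ is large. Put
$q=\lceil\log M\rceil$, and let $J$ be the largest integer with
$q^{J+1}\leq M$. Then $J\sim\log M/\log\log M$.

Take a uniformly random element of $\mathcal W_M$. Delete fewer than
$M/q$ letters from its end, so that its length is a multiple of $q^J$.
For $1\leq j\leq J$, cut the remaining word into blocks of length $q^j$,
and let $w_j$ be a uniformly random block. By subadditivity and concavity
of entropy,
\begin{equation}\label{blockentropy}
\frac{\log|\mathcal W_M|}{M}\leq\frac{H(w_j)}{q^j}+O(1/q).
\end{equation}

The numbers $t_j=q^{-j}\sum_\sigma\Ex\,\tau_\sigma(w_j)$ are bounded, and
they are non-increasing because each $\tau_\sigma$ is subadditive. So
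$t_{j-1}-t_j=O(1/J)$ for some $j$ with $2\leq j\leq J$. Put $n=q^j$.
Apply Lemma~\ref{blocks} to the $q$ blocks of length $n/q$ in $w_j$. Since
$n\geq q^2$ and $J\leq q$,
\[
\Ex\,\Delta(w_j)\leq n(t_{j-1}-t_j)+O(q+n/q)=O(n/J).
\]
The integer $\lceil\Delta(w_j)\rceil$ takes $O(n)$ values. Conditioning
on it and using Lemma~\ref{count}, we get
\[
H(w_j)\leq n\log\omega+O(\Ex\,\Delta(w_j)+\log n)=n\log\omega+O(n/J).
\]
Together with \eqref{blockentropy}, this proves the theorem.
\end{proof}

\section{Examples and limitations}

${\tt GrowthRate}$ is an exhaustive search, and we claim no bound on its
running time. The two examples below show that it cannot be replaced by
an exact test, nor by a stopping rule that depends only on the Cayley
graph.

\begin{enumerate}
\item Let $|S|\geq 2$. If $S$ generates $\Gamma$ freely, then
$\omega=|S|$. Otherwise all normal words avoid some fixed subword, so
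$\omega<|S|$. Freeness is undecidable for non-singular upper triangular
$3\times 3$ integer matrices \cite{CHK}. Hence no algorithm decides
whether $\omega(S)=|S|$ for finite $S\subseteq\GL(3,\Q)$.

\item Let $S_z$ consist of the four affine maps $x\mapsto 2x+a+bz$, where
$a,b\in\{0,1\}$, and their inverses, viewed as $2\times 2$ matrices.

Suppose that $z\geq 2$ is an integer. Every element of $B(n)$ has the
form $x\mapsto 2^ix+2^jc$, where $i$, $j$, $c$ are integers,
$|i|,|j|\leq n$, and $|c|\leq n(z+1)2^n$. The maps $2x$ and $2x+1$
generate a free monoid. Thus $\omega(S_z)=2$.

If $z$ is an indeterminate, then all four maps generate a free monoid,
and $\omega(S_z)\geq 4$. For each $n$, the labelled ball of radius $n$ in
this group agrees with the corresponding ball for every sufficiently
large integer $z$.

An algorithm that inspects only labelled balls would therefore give the
same answer for an indeterminate and for a large integer, if it halted on
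the former. Even when such an algorithm is required to work only in
$\GL(2,\Q)$, there is an obstruction. The maps $x\mapsto 2x+a+bz$ commute
with scalar matrices, and the same example shows that no radius depending
only on $d$, $|S|$, and $\varepsilon$ suffices: for large integers $z$ we
have $|B(n)|^{1/n}\geq 4$ although $\omega=2$. It is in this sense that
balls of a prescribed radius do not determine approximate growth in
$\GL(2,\Q)$ through $|B(n)|^{1/n}$. In particular, the constant in
Theorem~\ref{rate} must depend on the entries of $S$. The assertion in
the introduction about algorithms that see only balls is to be read with
these two precise meanings: no such algorithm exists for $\GL(2,\Q(z))$,
and over $\Q$ no stopping radius depending only on $d$, $|S|$, and
$\varepsilon$ exists for the upper bounds $|B(n)|^{1/n}$.
\end{enumerate}

\end{document}
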